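\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\LE}{\mathtt{LE}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Intersection of loop-erased walks and Minkowski sum of ranges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the probability that $k$ branches in Wilson's algorithm avoid each other is log-concave in $k$, for any finite Markov chain. For symmetric random walks, this bounds the expected volume of the Minkowski sum of two ranges by a constant times the squared expected length of one loop-erasure. We deduce that the growth exponent of loop-erased random walk in $\ZZ^3$ is at least $3/2$, and that two independent loop-erased walks in $\ZZ^3$ intersect infinitely often, which answers a question of Lyons, Peres and Schramm. For general Markov chains we answer their question negatively, by a construction modelled on critical fractal percolation.
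\end{abstract}

\section{Introduction}
The loop-erasure $\LE(X)$ of a path $X$ is the self-avoiding path obtained by deleting the cycles of $X$ in the order of their creation. Let $\gamma$ be the loop-erasure of a simple random walk in $\ZZ^3$ from the origin, and let $\gamma^n$ be $\gamma$ stopped when it leaves the ball of radius $n$. By Shiraishi \cite{Shi18} and Li and Shiraishi \cite{LS19}, there is a constant $\beta$, called the growth exponent, such that
\begin{equation}\label{eq:def_beta}
\EE|\gamma^n|\asymp n^{\beta}.
\end{equation}
Here $|\cdot|$ counts vertices, $f\lesssim g$ means $f\le Cg$ for an absolute constant $C$, and $f\asymp g$ means $f\lesssim g\lesssim f$. The bounds $1<\beta\le 5/3$ are due to Lawler \cite{Law99}, and simulations of Wilson \cite{Wil10} give $\beta\approx1.624$.

Recently, Asselah, Okada, Schapira and Sousi \cite{AOSS} and Bai, Chen and Peres \cite{BCP} estimated hitting probabilities of Minkowski sums
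$A+B=\{a+b:a\in A,b\in B\}$
of random walk ranges and other random sets. These are also results about intersections, since $A$ meets $x-B$ exactly when $x\in A+B$. The upper bounds in \cite{BCP} rest on a second moment theorem of Lyons, Peres and Schramm \cite{LPS}, whose original purpose was the following inequality \cite[Lemma 1.2]{LPS}. If $X,Y$ are independent transient (or killed) Markov chains with the same transition probabilities and arbitrary starting points, then
\begin{equation}\label{eq:LPS}
\PP(\LE(X)\cap Y\ne\emptyset)\ge 2^{-8}\,\PP(X\cap Y\ne\emptyset).
\end{equation}
Lyons, Peres and Schramm asked whether one may erase the loops of both chains:
\begin{equation}\label{eq:question}
\text{if $|X\cap Y|=\infty$ a.s., must $|\LE(X)\cap\LE(Y)|=\infty$ a.s.?}
\end{equation}
For simple random walk in $\ZZ^4$ the answer is positive by Lawler \cite{Law98}. The case of $\ZZ^3$ was left open. There the expected number of intersections is finite unless $2\beta\ge3$.

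In this paper, we answer \eqref{eq:question} both in $\ZZ^3$ and for general Markov chains.

\begin{theorem}\label{thm:Z3}
Consider simple random walks in $\ZZ^3$.
\begin{enumerate}[label=(\roman*)]
\item The growth exponent in \eqref{eq:def_beta} satisfies $\beta\ge 3/2$.
\item If $X,Y$ are independent, with arbitrary starting points, then almost surely $|\LE(X)\cap\LE(Y)|=\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:counter}
There is an irreducible transient Markov chain for which two independent copies $X,Y$, started from the same state, almost surely satisfy the following: each of them visits all but finitely many states, and yet $|\LE(X)\cap\LE(Y)|<\infty$.
\end{theorem}

\begin{remark}
By Shiraishi \cite{Shi19}, $\beta$ is the Hausdorff dimension of the scaling limit of loop-erased walk in $\ZZ^3$. This dimension therefore lies in $[3/2,5/3]$.
\end{remark}

Our main tool is an inequality for the following avoidance probabilities.

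\begin{definition}\label{def:q}
Let $V$ be a finite set, and consider a Markov chain on $\overline V:=V\cup\{\partial\}$ which is almost surely absorbed at $\partial$. For $x_1,\dots,x_k\in\overline V$, let $X^1,\dots,X^k$ be independent copies of the chain started from these points, and let
\[
q(x_1,\dots,x_k):=\PP\big(\LE(X^i)\cap X^j\cap V=\emptyset\text{ for all }i<j\big).
\]
For real functions $f_1,\dots,f_k$ on $\overline V$, let
\[
q(f_1,\dots,f_k):=\sum_{x_1,\dots,x_k\in\overline V}f_1(x_1)\cdots f_k(x_k)\,q(x_1,\dots,x_k).
\]
We identify a point with its indicator function.
\end{definition}

Wilson's algorithm \cite{Wil96} builds a random spanning tree rooted at $\partial$ by running the chain from each vertex in turn, until it hits the current tree, and adding its loop-erasure. The law of the tree does not depend on the order of the vertices. Thus $q(x_1,\dots,x_k)$ is the probability that the paths from $x_1,\dots,x_k$ to $\partial$ in this tree are disjoint in $V$.

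The key result of the paper says that $q$ satisfies a reverse Cauchy--Schwarz inequality.

\begin{theorem}\label{thm:main}
For every chain as in Definition \ref{def:q}, every $k\ge2$ and all nonnegative functions $f,g,f_3,\dots,f_k$ on $\overline V$,
\begin{equation}\label{eq:main}
q(f,g,f_3,\dots,f_k)^2\ge q(f,f,f_3,\dots,f_k)\,q(g,g,f_3,\dots,f_k).
\end{equation}
In particular, if $\mu$ is a probability measure on $V$ and $q_k:=q(\mu,\dots,\mu)$ with $k$ arguments, then $q_k^2\ge q_{k-1}q_{k+1}$.
\end{theorem}

\begin{remark}
The last statement follows by taking $g=\partial$, since an argument equal to $\partial$ can be dropped. As $q_1=1$, it gives $q_3\le q_2^2$. For an arbitrary symmetric relation between independent samples, a triple can be pairwise related with probability $q_2^{3/2}$ when a pair is related with probability $q_2$. So the Markov property is essential, although reversibility is not.
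\end{remark}

Besides Theorem \ref{thm:Z3}, this inequality has consequences that need no geometry. Firstly, let $T$ be the weighted uniform spanning tree of a finite connected network. Denote by $T[a,b]$ the path from $a$ to $b$ in $T$, and by $m(a,b,v)$ the unique common vertex of $T[a,b]$, $T[a,v]$ and $T[b,v]$.

\begin{corollary}\label{cor:UST}
For all vertices $a,b,v,z$ of a finite connected network,
\begin{equation}\label{eq:median}
\PP(m(a,b,v)=z)\le 2\,\PP(z\in T[a,v])\,\PP(z\in T[b,v]).
\end{equation}
If the network is vertex-transitive with $N$ vertices, and $a,v$ are independent uniform vertices, then
\begin{equation}\label{eq:transitive}
\EE|T[a,v]|\ge\sqrt N.
\end{equation}
\end{corollary}

A lower bound of order $\sqrt N$ in \eqref{eq:transitive} was conjectured by Benjamini and Kozma \cite{BK}. The complete graph shows that this order is optimal.

Secondly, the length of a loop-erasure controls the volume of a Minkowski sum.

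\begin{corollary}\label{cor:Mink}
Let $\mathcal R_1,\mathcal R_2$ be the ranges of two independent random walks in $\ZZ^d$ from the origin, with the same symmetric step distribution, killed with probability $\kappa\in(0,1)$ at each step. Let $\mathcal L$ be the loop-erasure of the first walk. Then
\[
(\EE|\mathcal L|)^2\ \ge\ \EE|\mathcal L+\mathcal R_2|\ \ge\ 2^{-8}\,\EE|\mathcal R_1+\mathcal R_2|.
\]
\end{corollary}

This explains the value $3/2$. For simple random walks in $\ZZ^3$ and $\kappa=n^{-2}$, the sum $\mathcal R_1+\mathcal R_2$ has expected volume of order $n^3$.

Loop-erased walk was introduced by Lawler, see \cite{Law91}, and was related to uniform spanning trees by Pemantle \cite{Pem} and Wilson \cite{Wil96}. An explicit lower bound on $\beta$ was recently obtained by Liu \cite{Liu}, by a different method using capacity and Brownian hitting estimates. To our knowledge the bound $3/2$ is new. Inequalities of the form \eqref{eq:main} are characteristic of the Lorentzian, or completely log-concave, polynomials of Br\"and\'en and Huh \cite{BH} and Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}. For chains without cycles, log-concavity can be derived from the theorem of Heilmann and Lieb \cite{HL} on matchings. The linear algebra in our proof is known (Oppenheim \cite{Opp}, Shenfeld and van Handel \cite{SvH}), and its use inside a combinatorial induction is in the spirit of Chan and Pak \cite{CP}. The new point is that such an induction closes for loop-erased walks. The lattice estimates in Sections \ref{sec:beta} and \ref{sec:io} are of the kind developed by Masson \cite{Mas}, Barlow and Masson \cite{BM} and Shiraishi \cite{Shi18,Shi19}. We prove the versions that we need.

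The paper is organized as follows. Section \ref{sec:main} proves Theorem \ref{thm:main} in four steps:
\begin{itemize}
\item In Section \ref{sec:weights} we write $q$ as a sum over disjoint paths, and obtain a recursion that deletes one vertex.
\item In Section \ref{sec:two} we treat two walks by Wilson's algorithm.
\item In Section \ref{sec:linear} we recall how to pass from point masses to nonnegative functions.
\item In Section \ref{sec:induction} we conclude by induction on the number of vertices.
\end{itemize}
Section \ref{sec:cor} proves Corollaries \ref{cor:UST} and \ref{cor:Mink}, Sections \ref{sec:beta} and \ref{sec:io} prove Theorem \ref{thm:Z3}, and Section \ref{sec:counter} proves Theorem \ref{thm:counter}. Section \ref{sec:remark} comments on the case of \eqref{eq:question} that remains open.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We call a real symmetric bilinear form \emph{hyperbolic} if it has at most one positive eigenvalue, counted with multiplicity. This property is preserved by taking limits and by adding zero rows and columns. If $M$ is hyperbolic, then
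\begin{equation}\label{eq:rCS}
M(f,g)^2\ge M(f,f)M(g,g)\qquad\text{whenever }M(g,g)\ge0,
\end{equation}
since otherwise $M$ would be positive definite on the plane spanned by $f$ and $g$. So it suffices to show that $q(\cdot,\cdot,f_3,\dots,f_k)$ is hyperbolic.

\subsection{Weights of disjoint paths}\label{sec:weights}
Let $p$ be the transition matrix. For $U\subset V$, let $\overline U=U\cup\{\partial\}$, let $p_U$ be the restriction of $p$ to $U\times U$, and set
\[
\Delta(U):=\det(I-p_U),\qquad G_U:=(I-p_U)^{-1},\qquad h_U(x):=\PP_x(X\subset\overline U).
\]
Here $\Delta(\emptyset)=1$, and the Green's function $G_U$ is extended by zero outside $U\times U$. By Cramer's rule,
\begin{equation}\label{eq:Cramer}
G_U(x,x)=\Delta(U\setminus\{x\})/\Delta(U),\qquad x\in U,
\end{equation}
and in particular $\Delta(U)>0$.

Let $\Omega_U(x,y)$ be the set of self-avoiding paths from $x$ to $y$ in $\overline U$. Write $p(\eta)$ for the product of the transition probabilities along $\eta$, and $U\setminus\eta$ for $U$ with the vertices of $\eta$ removed. Summing over the loops erased at the successive vertices of $\eta$ gives a product of diagonal Green's functions (see \cite[Section 9.5]{LL}). It telescopes by \eqref{eq:Cramer}, and we get
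\begin{align}
\PP_x(\LE(X)=\eta,\ X\subset\overline U)&=p(\eta)\frac{\Delta(U\setminus\eta)}{\Delta(U)},\qquad\eta\in\Omega_U(x,\partial),\label{eq:weight}\\
G_U(x,y)&=\sum_{\eta\in\Omega_U(x,y)}p(\eta)\frac{\Delta(U\setminus\eta)}{\Delta(U)},\qquad x,y\in U.\label{eq:Green}
\end{align}

For $x_1,\dots,x_k\in\overline U$, define
\[
Z_U(x_1,\dots,x_k):=\sum_{\eta_1,\dots,\eta_k}p(\eta_1)\cdots p(\eta_k)\,\Delta\big(U\setminus(\eta_1\cup\dots\cup\eta_k)\big),
\]
where the sum is over paths $\eta_i\in\Omega_U(x_i,\partial)$ that are pairwise disjoint in $U$. We extend $Z_U$ multilinearly to functions on $\overline U$. It is symmetric, and arguments equal to $\partial$ can be dropped. Applying \eqref{eq:weight} in the domains $V$, $V\setminus\eta_1$, $V\setminus(\eta_1\cup\eta_2),\dots$, we obtain
\begin{equation}\label{eq:qZ}
q=Z_V/\Delta(V).
\end{equation}

\begin{lemma}\label{lem:recursion}
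Let $v\in U$, let $U'=U\setminus\{v\}$, and let $p_v$ be the function $p(v,\cdot)$ on $\overline{U'}$. Then for $x_1,\dots,x_{k-1}\in\overline U$,
\[
Z_U(x_1,\dots,x_{k-1},v)=
\begin{cases}
Z_{U'}(x_1,\dots,x_{k-1},p_v),&\text{if }v\notin\{x_1,\dots,x_{k-1}\},\\
0,&\text{otherwise.}
\end{cases}
\]
\end{lemma}
\begin{proof}
The second case holds because the paths must be disjoint at $v$. In the first case, remove the first step $(v,w)$ of the last path. This is a bijection onto the systems of disjoint paths in $\overline{U'}$ started from $x_1,\dots,x_{k-1},w$, with $w$ ranging over $\overline{U'}$. It removes the factor $p(v,w)$ and leaves the set of unused vertices unchanged.
\end{proof}

\subsection{The case of two walks}\label{sec:two}

\begin{lemma}\label{lem:two}
For every $U\subset V$, the form $Z_U(\cdot,\cdot)$ is hyperbolic.
\end{lemma}
\begin{proof}
Write $h=h_U$. The rows with $h(x)=0$ vanish, and we discard them. On the remaining states, $p(x,y)h(y)/h(x)$ is the transition matrix of the chain conditioned to stay in $\overline U$. Run Wilson's algorithm for this chain, and write $x\sim y$ if $x,y$ belong to the same component of the tree after $\partial$ is deleted. In particular $x\sim\partial$ never holds. Starting the algorithm from $x$ and then $y$, we get from \eqref{eq:weight} that
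\[
\frac{Z_U(x,y)}{\Delta(U)}=h(x)h(y)-h(x)h(y)\PP(x\sim y).
\]
The first term has rank one. The matrix $(\ind_{x\sim y})$ is the sum of $\ind_C\otimes\ind_C$ over the components $C$, so the subtracted term is positive semidefinite. Hence there is at most one positive eigenvalue.
\end{proof}

\subsection{From points to nonnegative functions}\label{sec:linear}
A sum of hyperbolic forms need not be hyperbolic. It is so for the slices of a symmetric trilinear form, by the following argument of \cite{Opp,SvH}.

\begin{lemma}\label{lem:linear}
Let $\Theta$ be a symmetric trilinear form with nonnegative entries on a finite index set containing $\partial$, such that $\Theta(x,y,z)>0$ implies $\Theta(x,\partial,\partial)>0$. If $\Theta(\cdot,\cdot,x)$ is hyperbolic for every index $x$, then $\Theta(\cdot,\cdot,f)$ is hyperbolic for every $f\ge0$.
\end{lemma}
\begin{proof}
By continuity we may assume $f>0$. We may also assume $\Theta\ne0$, and discard the indices $x$ with $\Theta(x,\cdot,\cdot)=0$. The index $\partial$ remains. The matrix $A=\Theta(\cdot,\cdot,f)$ satisfies $A(x,\partial)>0$ for all $x$, so it is irreducible.

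Let $w(x)=(Af)(x)/f(x)>0$ and $Q(x,y)=A(x,y)/w(x)$. Then $Q$ is self-adjoint for the inner product $\langle g,g'\rangle_w=\sum_xw(x)g(x)g'(x)$, and $Qf=f$. By the Perron--Frobenius theorem, $1$ is the largest eigenvalue of $Q$ and it is simple. For any real $g$, \eqref{eq:rCS} applied to $\Theta(\cdot,\cdot,x)$ gives
\[
(Ag)(x)^2=\Theta(g,f,x)^2\ge\Theta(g,g,x)\,\Theta(f,f,x)=\Theta(g,g,x)\,w(x)f(x).
\]
Dividing by $w(x)$ and summing over $x$, we get
\[
\langle Qg,Qg\rangle_w\ge\Theta(g,g,f)=\langle g,Qg\rangle_w.
\]
So every eigenvalue of $Q$ satisfies $\lambda^2\ge\lambda$, and $1$ is the only positive one. Thus $\Theta(g,g,f)\le0$ on the hyperplane $\langle g,f\rangle_w=0$, which proves the lemma.
\end{proof}

\subsection{Induction on the domain}\label{sec:induction}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $k\ge2$. By \eqref{eq:rCS} and \eqref{eq:qZ}, it is enough to prove for every $U\subset V$ that
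\begin{equation}\label{eq:goal}
Z_U(\cdot,\cdot,f_3,\dots,f_k)\text{ is hyperbolic for all nonnegative }f_3,\dots,f_k\text{ on }\overline U.
\end{equation}
We use induction on $|U|$. For $U=\emptyset$ the form is one-dimensional.

Suppose first that $f_3,\dots,f_k$ are points $x_3,\dots,x_k$. If they all equal $\partial$, apply Lemma \ref{lem:two}. Otherwise we may assume by symmetry that $x_k=v\in U$. By Lemma \ref{lem:recursion}, the form is then either zero, or it is
\[
Z_{U\setminus\{v\}}(\cdot,\cdot,x_3,\dots,x_{k-1},p_v)
\]
with a zero row and column added. Since $p_v\ge0$, it is hyperbolic by the induction hypothesis.

Next we replace the points by functions, one at a time. Suppose \eqref{eq:goal} holds whenever $f_j,\dots,f_k$ are points. Fix nonnegative $f_3,\dots,f_{j-1}$ and points $x_{j+1},\dots,x_k$, and let
\[
\Theta(x,y,z):=Z_U(x,y,f_3,\dots,f_{j-1},z,x_{j+1},\dots,x_k).
\]
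Deleting two paths from a system of positive weight leaves a system of positive weight, so $\Theta(x,y,z)>0$ implies $\Theta(x,\partial,\partial)>0$. By Lemma \ref{lem:linear}, \eqref{eq:goal} holds whenever $f_{j+1},\dots,f_k$ are points. Taking $j=3,\dots,k$ completes the induction.
\end{proof}

\section{Applications}

\subsection{Changing the root, proof of Corollaries \ref{cor:UST} and \ref{cor:Mink}}\label{sec:cor}
For the random walk on a network, Wilson's algorithm produces the same tree $T$ in law from every root. This allows us to place the root at the meeting point.

\begin{proof}[Proof of Corollary \ref{cor:UST}]
Take $\partial=z$ in Definition \ref{def:q}. The paths $T[a,z]$ and $T[v,z]$ meet only at $z$ if and only if $z\in T[a,v]$. Likewise, the three paths from $a,b,v$ to $z$ meet pairwise only at $z$ if and only if $m(a,b,v)=z$. Hence
\[
q(\partial,\partial,v)=1,\qquad q(a,\partial,v)=\PP(z\in T[a,v]),\qquad q(a,b,v)=\PP(m(a,b,v)=z).
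\]
Apply Theorem \ref{thm:main} with $k=3$, $g=\partial$ and $f_3=v$. For every $f\ge0$ it gives
\begin{equation}\label{eq:f_median}
\sum_{x,y}f(x)f(y)\PP(m(x,y,v)=z)\le\Big(\sum_xf(x)\PP(z\in T[x,v])\Big)^2.
\end{equation}
For $f=s\ind_a+s^{-1}\ind_b$, the left side is at least $2\PP(m(a,b,v)=z)$. The infimum of the right side over $s>0$ is $4\PP(z\in T[a,v])\PP(z\in T[b,v])$, and \eqref{eq:median} follows.

Now let $a,b,v$ be independent uniform vertices. Taking $f$ and $f_3$ uniform in Theorem \ref{thm:main}, we get $\PP(m(a,b,v)=z)\le\PP(z\in T[a,v])^2$. In a transitive network neither side depends on $z$, so this reads $1/N\le(\EE|T[a,v]|/N)^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Mink}]
Since $-\mathcal R_2$ has the law of $\mathcal R_2$,
\[
\EE|\mathcal L+\mathcal R_2|=\sum_y\PP(\mathcal L\cap(y+\mathcal R_2)\ne\emptyset).
\]
The same holds with $\mathcal R_1$ in place of $\mathcal L$, so the second inequality follows from \eqref{eq:LPS}.

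For the first one, replace $\ZZ^d$ by the torus $(\ZZ/n\ZZ)^d$. The killed walk is the random walk on a network, stopped at an extra vertex $v$ which is joined to every point by conductance $\kappa$. By Wilson's algorithm rooted at $v$, $\PP(m(x,y,v)\ne v)$ is the probability that the killed walk from $y$ hits the loop-erasure of the killed walk from $x$. Let $f$ be the indicator of the torus, and sum \eqref{eq:f_median} over $z\ne v$. By translation invariance, the result is
\[
n^d\,\EE|\mathcal L+\mathcal R_2|\le n^d\,(\EE|\mathcal L|)^2.
\]
The lifetimes of the two walks are independent and geometric, so we may let $n\to\infty$ by dominated convergence.
\end{proof}

\subsection{Growth exponent, proof of Theorem \ref{thm:Z3}(i)}\label{sec:beta}
In this subsection and the next, all walks are simple random walks in $\ZZ^3$. Let
\[
B(x,r):=\{y\in\ZZ^3:|y-x|<r\},\qquad\jp x:=|x|\vee1,\qquad\alpha:=2-\beta\in(0,1).
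\]
For a path $\eta$ from $x$ and $\rho\ge1$, let $\eta^\rho$ be $\eta$ stopped when it leaves $B(x,\rho)$. Let $e_\rho(\eta)$ be the probability that a walk from $x$, stopped when it leaves $B(x,\rho)$, does not visit $\eta^\rho$ at a positive time. For $\rho<1$ we set $e_\rho=1$.

In addition to \eqref{eq:def_beta}, we cite two estimates from \cite[Corollary 1.3]{LS19}. The first is stated there for the loop-erasure of a stopped walk, and the two versions are comparable by \cite[Section 6]{Shi18}.

\begin{theorem}[\cite{Shi18,LS19}]\label{thm:cited}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For $\rho\ge1$, $\EE[e_\rho(\gamma)]\lesssim\rho^{-\alpha}$.
\item Let $1\le m\le n/2$, and let $X,Y$ be independent walks from $0$ stopped when they leave $B(0,n)$. The probability that $Y$ avoids the part of $\LE(X)$ after its last visit to $B(0,m)$ is $\lesssim(m/n)^\alpha$.
\end{enumerate}
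\end{theorem}

We also use freely the Harnack inequality and the standard Green's function estimates in \cite[Chapters 4 and 6]{LL}.

Let $V=B(0,N)$, and let $\partial$ be the complement of $V$ glued into one vertex. We write $\eta=\LE(X)$ for the walk $X$ absorbed at $\partial$, and for $U\subset V$ we abbreviate
\[
\EE_x^U[F]:=\EE_x\big[F(\eta)\ind_{X\subset\overline U}\big].
\]
Let $x\ne z$ be points of $U$. Cutting a path at $z$ and using \eqref{eq:weight} and \eqref{eq:Green}, we have for every $F\ge0$
\[
\EE_x^U\big[\ind_{z\in\eta}F(\text{part of $\eta$ from $z$ on})\big]=\EE_z^U\Big[F(\eta)\,\frac16\sum_{y:|y-z|=1}G_{U\setminus\eta}(x,y)\Big].
\]
Since $G_{U\setminus\eta}$ is symmetric, the average over $y$ is the expected number of visits to $x$ by a walk from $z$, before its first positive time outside $U\setminus\eta$. If $x\notin B(z,\rho)$, we stop this walk when it leaves $B(z,\rho)$, and obtain
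\begin{equation}\label{eq:cut}
\EE_x^U\big[\ind_{z\in\eta}F(\text{part of $\eta$ from $z$ on})\big]\le\EE_z^U\Big[F(\eta)\,e_\rho(\eta)\max_{y\in B(z,\rho+1)}G_{U\setminus\eta}(y,x)\Big].
\end{equation}

\begin{lemma}\label{lem:local}
Let $\rho>0$ and $B(z,8\rho)\subset U\subset V$.
\begin{enumerate}[label=(\alph*)]
\item We have $\EE_z^U[e_\rho]\lesssim\rho^{-\alpha}h_U(z)$.
\item If $x\in U\setminus B(z,8\rho)$, then
$\EE_x^U[\ind_{z\in\eta}]\lesssim\rho^{-\alpha}G_U(x,z)h_U(z)\lesssim\rho^{-1-\alpha}h_U(x)$.
\item If $r=|w-z|\ge16\rho$ and $B(z,2r)\subset U$, then
$\EE_z^U[e_\rho\ind_{w\in\eta}]\lesssim\rho^{-\alpha}r^{-1-\alpha}h_U(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\rho<1$, (a) is trivial, and (b) follows from \eqref{eq:weight}, \eqref{eq:Green} and the Markov property at the hitting time of $z$. So let $\rho\ge1$ in these two parts.

(a) Let $\zeta$ be a possible value of $\eta^\rho$, let $y$ be its endpoint, and let $\zeta^\circ=\zeta\setminus\{y\}\subset B(z,\rho)$. By \eqref{eq:weight},
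\begin{equation}\label{eq:prefix}
\EE_z^U\big[\ind_{\eta^\rho=\zeta}\,F(\text{part of $\eta$ from $y$ on})\big]=p(\zeta)\frac{\Delta(U\setminus\zeta^\circ)}{\Delta(U)}\,\EE_y^{U\setminus\zeta^\circ}[F].
\end{equation}
By \eqref{eq:Cramer}, the ratio of determinants is a product of Green's functions. So it increases to a limit $D(\zeta)$ as $U$ increases to $\ZZ^3$. Let $\theta$ be the probability that a walk from $y$ leaves $B(z,4\rho)$ before hitting $\zeta^\circ$. By the Harnack inequality,
\[
h_{U\setminus\zeta^\circ}(y)\le\theta\max_{B(z,5\rho)}h_U\lesssim\theta\,h_U(z).
\]
A walk from outside $B(z,4\rho)$ never visits $B(z,\rho)$ with probability $\gtrsim1$. Thus the infinite-volume version of \eqref{eq:prefix} gives
\[
\PP(z+\gamma^\rho=\zeta)=p(\zeta)D(\zeta)\,\PP_y(\text{the walk never hits }\zeta^\circ)\gtrsim p(\zeta)D(\zeta)\theta.
\]
Therefore $\EE_z^U[\ind_{\eta^\rho=\zeta}]\lesssim h_U(z)\PP(z+\gamma^\rho=\zeta)$, and Theorem \ref{thm:cited}(a) applies.

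(b) By the Harnack inequality, the maximum in \eqref{eq:cut} is $\lesssim G_U(x,z)$. Together with (a), this gives the first bound. Let $\pi$ be the probability that a walk from $x$ hits $B(z,\rho)$ before leaving $U$. Then $G_U(x,z)\lesssim\pi/\rho$, while $h_U(x)\gtrsim\pi h_U(z)$ by the Harnack inequality. This gives the second bound.

(c) If $r<3$, the claim follows from (a). Otherwise, let $\zeta$ be a possible value of $\eta$ stopped when it leaves $B(z,\rho)$. Then $B(w,r/2)\subset U\setminus\zeta^\circ$, and the endpoint $y$ of $\zeta$ is outside $B(w,r/2)$. By (b) with centre $w$ and radius $r/16$,
\[
\EE_y^{U\setminus\zeta^\circ}[\ind_{w\in\eta}]\lesssim r^{-1-\alpha}\,\EE_y^{U\setminus\zeta^\circ}[1].
\]
Since $e_\rho(\eta)$ is determined by $\zeta$, \eqref{eq:prefix} gives $\EE_z^U[e_\rho\ind_{w\in\eta}]\lesssim r^{-1-\alpha}\EE_z^U[e_\rho]$. Now use (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z3}(i)]
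Let $N$ be large, $a=0$ and $b=(\lfloor N/2\rfloor,0,0)$. We claim that
\begin{equation}\label{eq:one_point}
\PP_x(z\in\eta)\lesssim\jp{z-x}^{-1-\alpha},\qquad x\in\{a,b\},\ z\in V.
\end{equation}
For $z\ne x$, let $\delta$ be the distance from $z$ to $\ZZ^3\setminus V$, and use Lemma \ref{lem:local}(b) with $U=V$ and $\rho=(|z-x|\wedge\delta)/8$. If $|z|\le3N/4$, then $\rho\asymp|z-x|$ and \eqref{eq:one_point} follows. Otherwise $\rho\asymp\delta$ and $G_V(x,z)\lesssim\delta N^{-2}$, so the probability is $\lesssim\delta^{1-\alpha}N^{-2}\lesssim N^{-1-\alpha}$. This proves the claim.

Two independent walks from $a$ and $b$ intersect before leaving $V$ with probability $\gtrsim1$. Indeed, their number of intersections has mean $\gtrsim N$ and second moment $\lesssim N^2$; see \cite[Chapter 3]{Law91}. By \eqref{eq:LPS} and Wilson's algorithm, the uniform spanning tree of $\overline V$ satisfies $\PP(m(a,b,\partial)\in V)\gtrsim1$. Summing \eqref{eq:median} over $z\in V$, we conclude that
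\[
1\lesssim\sum_{z\in V}\PP_a(z\in\eta)\PP_b(z\in\eta)\lesssim\sum_{z\in V}\jp{z-a}^{-1-\alpha}\jp{z-b}^{-1-\alpha}\lesssim N^{1-2\alpha}.
\]
Hence $\alpha\le1/2$, that is, $\beta\ge3/2$.
\end{proof}

\subsection{Infinitely many intersections, proof of Theorem \ref{thm:Z3}(ii)}\label{sec:io}
We use the second moment method. Since the case $\beta=3/2$ has not been excluded, we need a two-point bound that loses only a constant factor.

Fix $K\ge2$ such that, for all $r\ge1$, a walk from outside $B(x,Kr)$ visits $B(x,r)$ with probability at most $1/2$. Recall also the mean value inequality: if $s\ge1$, and $u\ge0$ is subharmonic in $B(z,2s)$, then
\begin{equation}\label{eq:mean_value}
\max_{B(z,s)}u\lesssim s^{-3}\sum_{y\in B(z,2s)}u(y).
\end{equation}

\begin{lemma}\label{lem:avoid}
Let $1\le r\le n$, $|y-y'|\le r$ and $B(y,n)\subset V$. Let $\eta$ start from $y$. Then the probability that an independent walk from $y'$ leaves $B(y,n)$ without hitting $\eta$ inside this ball is $\lesssim(r/n)^\alpha$.
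\end{lemma}
\begin{proof}
We may assume $n\ge10Kr$. Let $B'=B(y,n/K)$, and use the two walks as the first two steps of Wilson's algorithm for the tree $T$ on $\overline V$. Given the event in the statement, with probability at least $1/2$ the second walk does not come back to $B'$. In that case it joins $\eta$ outside $B'$, so that $T[y,y']\not\subset B'$. It thus suffices to bound the probability that $y$ and $y'$ are not connected by edges of $T$ inside $B'$.

This is a decreasing event in the edges inside $B'$. By negative association of the uniform spanning tree (see \cite[Section 4.2]{LP}), its probability does not decrease if we glue all vertices outside $B'$ together. After this gluing, it is the probability that $\LE(X)\cap Y\cap B'=\emptyset$, where $X$ and $Y$ start from $y$ and $y'$ and are stopped when they leave $B'$.

The endpoints of $X$ and $Y$ coincide with probability $\lesssim1/n\le(r/n)^\alpha$. If they do not coincide, then on this event $Y$ avoids the part of $\LE(X)$ after its last visit to $B(y,4r)$. By the Harnack inequality, moving the starting point of $Y$ to $y$ changes the probability of this last event by a bounded factor. We conclude by Theorem \ref{thm:cited}(b).
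\end{proof}

\begin{lemma}\label{lem:two_point}
Let $g(z)=\PP(z\in\gamma)$, and for $z\ne w$ let $g(z,w)$ be the probability that $\gamma$ visits $z$ and later $w$. Then
\[
g(z)\lesssim\jp z^{\beta-3},\qquad g(z,w)\lesssim\jp z^{\beta-3}\jp{w-z}^{\beta-3}.
\]
\end{lemma}
\begin{proof}
Note that $\beta-3=-1-\alpha$. As $N\to\infty$, the path $\eta$ from the origin agrees with $\gamma$ on longer and longer initial segments. By Fatou's lemma, it is enough to prove the bounds for $\eta$ and large $N$, and we keep the notation $g$. The first bound is \eqref{eq:one_point}, which also gives the second one when $z=0$.

Let $R=|z|\ge1$, $r=|w-z|$ and $\rho=(r\wedge R)/16$. By \eqref{eq:cut},
\begin{equation}\label{eq:start}
g(z,w)\le\EE_z\Big[e_\rho(\eta)\ind_{w\in\eta}\max_{y\in B(z,\rho+1)}G_{V\setminus\eta}(y,0)\Big].
\end{equation}
The maximum is $\lesssim1/R$. If $R\le100Kr$, then $\rho\asymp R$ and Lemma \ref{lem:local}(c) finishes the proof.

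Suppose now that $R>100Kr$. The function $G_{V\setminus\eta}(\cdot,0)$ is subharmonic in $V\setminus\{0\}$. By \eqref{eq:mean_value} and \eqref{eq:start}, there is a deterministic $y'\in B(z,4r)$ such that
\begin{equation}\label{eq:y_prime}
g(z,w)\lesssim\EE_z\big[e_\rho(\eta)\ind_{w\in\eta}\,G_{V\setminus\eta}(y',0)\big].
\end{equation}
For $\zeta\in\Omega_V(y',0)$, let $\omega(\zeta)=p(\zeta)\Delta(V\setminus\zeta)/\Delta(V)$. For every $x\in V$ and $F\ge0$,
\begin{equation}\label{eq:swap}
\EE_x\big[F(\eta)G_{V\setminus\eta}(y',0)\big]=\sum_\zeta\omega(\zeta)\,\EE_x^{V\setminus\zeta}[F],
\end{equation}
because by \eqref{eq:weight} and \eqref{eq:Green} both sides are the same sum over disjoint pairs $(\eta,\zeta)$. Apply this to \eqref{eq:y_prime}, and enlarge the domain $V\setminus\zeta$ to $U_\zeta:=(V\setminus\zeta)\cup B(z,2r)$. By Lemma \ref{lem:local}(c),
\begin{equation}\label{eq:enlarged}
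g(z,w)\lesssim r^{-1-2\alpha}\sum_\zeta\omega(\zeta)\,h_{U_\zeta}(z).
\end{equation}

Next we undo the enlargement. Let $M=\max_{B(z,2r)}h_{U_\zeta}$. A walk from $B(z,2r)$ leaves $B(z,2Kr)$ at a point of $B(z,3Kr)$. To stay in $U_\zeta$ afterwards, it must either avoid $\zeta$ or return to $B(z,2r)$. Hence $M\le\max_{B(z,3Kr)}h_{V\setminus\zeta}+M/2$. Since $h_{V\setminus\zeta}$ is subharmonic in $V$, \eqref{eq:mean_value} gives
\[
h_{U_\zeta}(z)\le M\lesssim r^{-3}\sum_{y\in B(z,6Kr)}h_{V\setminus\zeta}(y).
\]
Insert this into \eqref{eq:enlarged}, and use \eqref{eq:swap} with $F=1$. For some $y\in B(z,6Kr)$ we get
\[
g(z,w)\lesssim r^{-1-2\alpha}\,\EE_y\big[G_{V\setminus\eta}(y',0)\big].
\]
Here $|y-y'|\le10Kr\le R/10$ and $|y|\ge3R/4$. To reach $0$, the walk from $y'$ must first leave $B(y,R/4)$ without hitting $\eta$. Its expected number of visits to $0$ after that is $\lesssim1/R$. So by Lemma \ref{lem:avoid},
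\[
g(z,w)\lesssim r^{-1-2\alpha}R^{-1}(r/R)^\alpha=R^{-1-\alpha}r^{-1-\alpha}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z3}(ii)]
Let $\widehat\gamma$ be an independent copy of $\gamma$, and let
\[
I_n:=|\gamma\cap\widehat\gamma\cap B(0,n)|,\qquad\Sigma_n:=\sum_{z\in B(0,n)}\jp z^{2\beta-6}.
\]
We have $\Sigma_{2n}\asymp\Sigma_n$, and $\Sigma_n\to\infty$ by part (i). By Lemma \ref{lem:two_point},
\begin{equation}\label{eq:second}
\EE[I_n^2]\le\sum_{z\in B(0,n)}g(z)^2+4\sum_{z\ne w\in B(0,n)}g(z,w)^2\lesssim\Sigma_n^2.
\end{equation}
By \eqref{eq:def_beta} and Lemma \ref{lem:two_point}, $\sum_{z\in B(0,n)}g(z)\asymp n^\beta$. So for a large constant $L$, the sum of $g$ over the annulus $B(0,L^{j+1})\setminus B(0,L^j)$ is $\gtrsim L^{j\beta}$. By the Cauchy--Schwarz inequality, the sum of $g^2$ over this annulus is $\gtrsim L^{j(2\beta-3)}$. Summing over $j$, we get $\EE[I_n]\gtrsim\Sigma_n$. With \eqref{eq:second} and the Paley--Zygmund inequality, this gives $\PP(I_n\ge\EE[I_n]/2)\gtrsim1$, and thus
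\[
\PP(|\gamma\cap\widehat\gamma|=\infty)>0.
\]

Let $T,\widehat T$ be independent uniform spanning trees of $\ZZ^3$. By \cite{Pem} (see also \cite[Chapter 10]{LP}), $T$ is almost surely connected with one end, its law is mixing under translations, and its ray from $x$ is distributed as the loop-erasure of a walk from $x$. Any two rays of $T$ differ by a finite set. Hence the event that the ray of $T$ from $x$ meets the ray of $\widehat T$ from $y$ infinitely often does not depend on $x,y$, and it is translation invariant. The pair $(T,\widehat T)$ is mixing, hence ergodic, so this event has probability one.
\end{proof}

\subsection{Critical fractal percolation, proof of Theorem \ref{thm:counter}}\label{sec:counter}
We shall build finite chains in which the intersection of two loop-erasures imitates fractal percolation on the line with $p=1/2$. In that model each interval is cut into two halves, and each half is kept with probability $1/2$. It is critical, so it dies out.

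\begin{definition}
A \emph{block} is a finite set $W$ with weights $c(x,y)\ge0$ forming a strongly connected directed graph, an entrance distribution $\mu$, and exit weights $\nu\ge0$ which are not all zero. Sample a spanning tree $t$ of $W$, directed towards a root $o_t$, with probability proportional to
\[
\nu(o_t)\prod_{(x,y)\in t}c(x,y).
\]
The \emph{crossing} of the block is the path in $t$ from an independent $\mu$-distributed vertex to $o_t$. Denote by $\pi(W)$ the probability that two independent crossings intersect.
\end{definition}

Add to a block an absorbing state $\partial$ and weights $c(x,\partial)=\varepsilon\nu(x)$. Consider the chain started from $\mu$ with transition probabilities proportional to the weights. By Wilson's theorem \cite{Wil96}, its loop-erasure is distributed as the path from the starting point to $\partial$ in a tree rooted at $\partial$, sampled with probability proportional to the product of its weights. As $\varepsilon\to0$, the trees with only one edge into $\partial$ dominate. Also, the chain is irreducible when $\varepsilon=0$. Therefore, as $\varepsilon\to0$,
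\begin{equation}\label{eq:weak_exit}
\text{$\LE(X)\setminus\{\partial\}$ converges in law to the crossing, and }\PP(W\subset X)\to1.
\end{equation}

\begin{lemma}\label{lem:block}
The infimum of $\pi(W)$ over all blocks is $0$.
\end{lemma}
\begin{proof}
For $\delta>0$, let $H_\delta$ be the block on $\{A_1,A_2,B_1,B_2\}$ whose nonzero weights are
\[
b(A_i,B_i)=b(B_i,A_i)=1\quad(i=1,2),\qquad b(A_1,B_2)=b(A_2,B_1)=\delta.
\]
Its entrance distribution is uniform on $\{A_1,A_2\}$, and its exit weights are $\ind_{\{B_1,B_2\}}$. By symmetry, the root is uniform on $\{B_1,B_2\}$. A tree rooted at $B_1$ consists of the edges $(B_2,A_2)$ and $(A_2,B_1)$, together with either $(A_1,B_1)$ or $(A_1,B_2)$. The second choice has conditional probability $\delta/(1+\delta)$. So as $\delta\to0$, the crossing of $H_\delta$ converges to the single edge $(A_i,B_j)$, where $i$ and $j$ are independent and uniform.

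Given any block $(W,c,\mu,\nu)$, form a block $W'$ by putting a copy $W_s$ of $W$ at each vertex $s$ of $H_\delta$. For $s\ne s'$, join $x\in W_s$ to $y\in W_{s'}$ with weight $\varepsilon\,b(s,s')\nu(x)\mu(y)$. The entrance distribution is $\mu/2$ on each of $W_{A_1},W_{A_2}$, and the exit weights are $\nu$ on each of $W_{B_1},W_{B_2}$.

As $\varepsilon\to0$, the trees with exactly three edges between different copies dominate. Such a tree consists of a rooted spanning tree of $H_\delta$, a rooted spanning tree $t_s$ in each copy, and, for each edge $(s,s')$ of the first tree, an edge from $o_{t_s}$ to some vertex of $W_{s'}$. Its weight factorizes over these choices. Thus the crossing of $W'$ converges in law to the following path: take a crossing of $H_\delta$, and replace each of its vertices $s$ by an independent crossing of $W_s$.

Let $\varepsilon\to0$ and then $\delta\to0$. In the limit, two independent crossings of $W'$ use the same $A$-copy with probability $1/2$, and independently the same $B$-copy with probability $1/2$. In each common copy they intersect with probability $\pi(W)$, independently. So
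\[
\pi(W')\longrightarrow1-\Big(1-\frac{\pi(W)}2\Big)^2=\pi(W)-\frac{\pi(W)^2}4,
\]
which is the recursion for the survival probability of critical fractal percolation. The infimum $\pi_*$ therefore satisfies $\pi_*\le\pi_*-\pi_*^2/4$, and $\pi_*=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
By Lemma \ref{lem:block}, take disjoint blocks $(W_k,c_k,\mu_k,\nu_k)$, $k\ge1$, with $\pi(W_k)<2^{-k}$. Join $x\in W_k$ to $y\in W_{k+1}$ with weight $\varepsilon_k\nu_k(x)\mu_{k+1}(y)$. Add a starting state $o$, joined to $W_1$ with weights $\mu_1$, and let the transition probabilities be proportional to the weights.

This chain enters each $W_k$ with distribution $\mu_k$, and never returns to a block that it has left. So its loop-erasure is the concatenation of the loop-erasures within the blocks. By \eqref{eq:weak_exit}, we can choose $\varepsilon_k>0$ so small that
\[
\PP(W_k\not\subset X)\le2^{-k},\qquad\PP(\LE(X)\cap\LE(Y)\cap W_k\ne\emptyset)\le2^{-k}.
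\]
Both almost sure statements now follow from the Borel--Cantelli lemma.

It remains to make the chain irreducible. Let $\tau_k<\infty$ be its expected time in $W_k$, and choose $\kappa_k\in(0,1)$ with $\sum_k\kappa_k\tau_k<1$. At each step in $W_k$, let the chain jump to $o$ with probability $\kappa_k$. The new chain is irreducible. It returns to $o$ with probability less than one, so it is transient. Its path after the last visit to $o$ determines its loop-erasure, and the law of this path is absolutely continuous with respect to that of the old chain. So both almost sure statements still hold.
\end{proof}

\subsection{Remark on general reversible chains}\label{sec:remark}
The chain of Theorem \ref{thm:counter} is not reversible, and we do not settle \eqref{eq:question} for all reversible chains. For a finite reversible chain absorbed at $\partial$, summing \eqref{eq:median} over $z\in V$ and using \eqref{eq:LPS} gives
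\[
\EE|\LE(X)\cap\LE(Y)\cap V|\ge2^{-9}\,\PP(X\cap Y\cap V\ne\emptyset).
\]
It is natural to ask whether the expectation can be replaced by the probability of intersection, at the cost of a smaller constant. In $\ZZ^3$, our argument also leaves open the strict inequality $\beta>3/2$.

\end{document}
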